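\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ts}{\tau_*}
\newcommand{\ps}{\phi_*}

\title{A secant condition with delay, and the global stability\\
of the delayed logistic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The positive equilibrium of $\dot N=N\,(r-aN-bN(t-h))$ is shown to be globally
asymptotically stable up to and including the first Hopf bifurcation, for all
$0\le a<b$. Thus local stability implies global stability. The proof measures
the phase of each block in the feedback loop as an angle between signals in
$L^2$, as in Sontag's secant condition for passive systems. For $a=0$, it gives
a proof of Wright's conjecture that needs no computer.
\end{abstract}

\section{Introduction}

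A basic model for a population whose growth is limited both by its present size
and by its past size is the delayed logistic equation
\begin{equation}\label{N}
\dot N(t)=N(t)\,\bigl(r-aN(t)-bN(t-h)\bigr),
\end{equation}
with $r,b,h>0$ and $a\ge0$; see \cite{kuang}. If $a\ge b$, the equilibrium
$N^*=r/(a+b)$ attracts all positive solutions, whatever the delay
\cite{lenhart}. If $a<b$, its linearization has no growing mode exactly when
\begin{equation}\label{cond}
rh\;\le\;\sqrt{\frac{b+a}{b-a}}\;\arccos\Bigl(-\frac ab\Bigr).
\end{equation}
The problem is whether this local condition also decides the global behavior.

For $a=0$ the bound is $\pi/2$, and the affirmative answer is known as Wright's
conjecture. Wright \cite{wright} proved convergence for $rh\le3/2$ in 1955. The
remaining interval was covered some sixty years later by B\'anhelyi, Csendes,
Krisztin and Neumaier \cite{bckn} and by van den Berg and Jaquette \cite{vdbj}.
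Both of these proofs are computer-assisted.

For $0<a<b$, to our knowledge, the problem has not been settled for any value of
$a/b$. Sufficient conditions can be found in \cite{seifert,kuang,flot}. The best
explicit one we know comes from the extension of Wright's $3/2$ theorem by Liz,
Tkachenko and Trofimchuk \cite{ltt}, which applies to \eqref{N} through a
substitution given in Section~\ref{ext}. With $\delta=a/b$ and $\tau=bN^*h$, it
reads
\[
e^{-\delta\tau}\;>\;\frac1\delta\,\ln\frac{1+\delta}{1+\delta^2}\,.
\]
(For $\delta=0.5$ this allows delays up to $\tau\approx2.02$, whereas
\eqref{cond} allows $2.42$. For $\delta=0.99$ the two numbers are $5.3$ and
$21.3$, and their ratio is unbounded as $\delta\to1$.) Refinements for related
equations appear in \cite{ltt2,diaz}; these also stop short of the linear
threshold.

We prove that \eqref{cond} is the exact condition for global stability. The
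method comes from Sontag's proof \cite{sontag} of the secant condition for
cascades of passive systems. There, passivity ties the gain of each block to
the angle in $L^2$ between its input and its output, and the triangle
inequality on the sphere forces the angles around a negative feedback loop to
add up to at least $\pi$. We regard the delay as a continuum of blocks, each of
which turns the signal by an infinitesimal angle. The new ingredient is a set of
exact identities that control the speed of this rotation for solutions of any
amplitude.

Section~\ref{stat} states the result and explains how it is a secant condition.
Section~\ref{ext} draws consequences for other models, including the
Mackey--Glass equations. The proof occupies Section~\ref{proof}, and
Section~\ref{lin} treats the linearized equation.

\section{Notations, Definitions, and Statement of Main Result}\label{stat}

A \emph{positive solution} of \eqref{N} is one whose initial function on
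$[-h,0]$ is continuous and nonnegative, with $N(0)>0$. We put $y=N/N^*-1$ and
measure time in units of $1/(bN^*)$. The equation becomes
\begin{equation}\label{y}
\dot y(t)=-\bigl(1+y(t)\bigr)\bigl(\delta y(t)+y(t-\tau)\bigr),\qquad y>-1,
\end{equation}
with $\delta\in[0,1)$ and $\tau$ as above. Let
\[
\omega=\sqrt{1-\delta^2},\qquad \ps=\arccos(-\delta),\qquad \ts=\ps/\omega .
\]
Then \eqref{cond} says that $\tau\le\ts$. Note that $\ts$ increases with
$\delta$, and that $\sin\ps/\ps=1/\ts$.

We write $\rho=1+y$ and $x=\ln\rho$. For any signal $u$, we let
$u_\pm(t)=u(t\pm\tau)$. A \emph{bounded entire solution} is a solution of
\eqref{y} on all of $\R$ for which $x$ is bounded.

\medskip\noindent
{\bf Theorem.} Let $0\le a<b$. If \eqref{cond} holds, then $N^*$ is stable, every
positive solution of \eqref{N} converges to $N^*$, and $y\equiv0$ is the only
bounded entire solution of \eqref{y}. If \eqref{cond} fails, then $N^*$ is
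unstable.

\medskip
To see the link with \cite{sontag}, view \eqref{y} as the system
$\dot y=(1+y)(u-\delta y)$ under the feedback $u=-y_-$. Volterra's function
$y-\ln(1+y)$ has derivative $uy-\delta y^2$. For $\delta>0$ the system is
therefore output strictly passive, with secant gain $1/\delta=b/a$. Along a
sustained oscillation, $u$ and $y$ have the same mean square, so the angle
between them is $\arccos\delta$. The delay has to supply the rest of $\pi$,
namely $\ps$. Accordingly, for $a>0$, condition \eqref{cond} can be written as
\[
\frac ba\;\le\;\sec\vartheta,\qquad\text{where }\vartheta\in(0,\pi/2)
\text{ solves }\ \vartheta+aN^*h\tan\vartheta=\pi .
\]

The case $a=0$ recovers the theorem of \cite{bckn,vdbj}, on which our proof does
not rely:

\medskip\noindent
{\bf Corollary.} If $0<\alpha\le\pi/2$, then every solution of
$\dot y(t)=-\alpha y(t-1)(1+y(t))$ with $y>-1$ tends to zero.

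\section{Extensions}\label{ext}

The Theorem applies at once to
$\dot N=N\,(r-aN^\nu-bN(t-h)^\nu)$ with $\nu>0$, because $N^\nu$ satisfies
\eqref{N} with $r,a,b$ multiplied by $\nu$. On the other hand, the hypothesis
$a\ge0$ cannot be dropped: for $a<0$, a locally stable equilibrium may coexist
with solutions that blow up \cite{gnr}.

Consider next linear decay with a delayed power-law repression,
\begin{equation}\label{power}
\dot u(t)=-u(t)+u(t-\sigma)^{-k},\qquad u>0,\quad k>1 .
\end{equation}
The growth rate $z=\dot u/u$ satisfies $\ln(1+z)=-\ln u-k\ln u(t-\sigma)$, and
hence $\dot z=-(1+z)(z+kz(t-\sigma))$. Up to a change of time scale, this is
\eqref{y} with $\delta=1/k$ and $\tau=k\sigma$. Suppose that
\[
\sigma\;\le\;\sigma_k:=\frac{\arccos(-1/k)}{\sqrt{k^2-1}}\,,
\]
which is the linear threshold for \eqref{power}. Then $z\to0$. Thus both
$\ln u+k\ln u(t-\sigma)$ and $\ln u-\ln u(t-\sigma)$ tend to zero, and $u\to1$.
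Likewise, $u\equiv1$ is the only solution on $\R$ with $\ln u$ bounded.

Equation \eqref{power} is the limit, for a large production rate, of the two
Mackey--Glass equations
\[
\dot P(t)=-\gamma P(t)+\frac{\beta P(t-h)^j}{1+P(t-h)^n},\qquad j=0\text{ or }1 .
\]
It has been conjectured that local stability implies global stability for these
as well \cite{ltt,ar}. We do not prove that conjecture in full, but we obtain its
asymptotic form.

\medskip\noindent
{\bf Proposition.} Fix $k=n-j>1$ and $\sigma=\gamma h$. If $\sigma<\sigma_k$, then
for all sufficiently large $\beta/\gamma$ the positive equilibrium $P^*$ attracts
all positive solutions. If $\sigma>\sigma_k$, then $P^*$ is unstable for all
sufficiently large $\beta/\gamma$.

\medskip
To prove this, let $u=P/P^*$ and $\epsilon=(P^*)^{-n}$, so that $\epsilon\to0$ as
$\beta/\gamma\to\infty$. In time units of $1/\gamma$ we have
\[
\dot u=-u+f_\epsilon(u(t-\sigma)),\qquad
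f_\epsilon(u)=\frac{(1+\epsilon)u^j}{\epsilon+u^n}.
\]
Here $f_\epsilon(1)=1$, and $f_\epsilon\to u^{-k}$ in $C^1$ on compact subsets of
$(0,\infty)$. The second claim follows by linearization.

For the first, note that $f_\epsilon(u)>u$ on $(0,1)$. If $\dot u(t)\le0$ and
$u(t)\le u(t-\sigma)$, it follows that $u(t-\sigma)\ge1$, and then $\dot u\ge-u$
gives $u(t)\ge e^{-\sigma}$. Applied at running minima, this shows that each
positive solution is bounded away from zero. Applied at the minimum over its
$\omega$-limit set, it shows that the solutions in that set satisfy
$u\ge e^{-\sigma}$. For $\epsilon\le1$ we have $f_\epsilon\le2u^{-k}$, so they
also satisfy $u\le2e^{k\sigma}$.

Since $\sigma<\sigma_k$, the linearization of \eqref{power} is exponentially
stable. Hence there is an $\eta>0$ such that, for all small $\epsilon$, any
solution that is $\eta$-close to $1$ on an interval of length $\sigma$ converges
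to $1$. If there were nonconvergent solutions for a sequence $\epsilon\to0$,
their $\omega$-limit sets would contain solutions on $\R$ with values in
$[e^{-\sigma},2e^{k\sigma}]$ and $|u(0)-1|\ge\eta$. A locally uniform limit of
these would be a solution of \eqref{power} of the kind just excluded.

\section{Proof of Main Result}\label{proof}

We assume throughout this section that $\tau\le\ts$. Instability for $\tau>\ts$
is shown in Section~\ref{lin}.

\subsection*{Reduction to entire solutions}

We have $\dot x=-\delta y-y_-\le2$. If $x(t)>0$ and $\dot x(t)\ge0$ at some
$t\ge\tau$, then $x(t-\tau)\le0$, so $x(t)\le2\tau$. Thus $x$ is bounded above in
forward time. Then $\dot x$ is bounded below, and the same argument bounds $x$
below. So the $\omega$-limit set of any positive solution consists of bounded
entire solutions.

Suppose that the zero solution is unstable. Then there are solutions with
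initial data tending to zero that first reach a fixed level $|x|=\eta$ at times
$t_i\to\infty$. A limit of their translates by $t_i$, continued forward, is a
nonzero bounded entire solution.

It is therefore enough to fix a bounded entire solution $y$ and prove that it
vanishes.

\subsection*{A rough bound on the amplitude}

For $\delta<1/2$ define
\[
\kappa=\frac{2(1-\delta)(2-\delta)}{1-2\delta}
=4+\frac{2\delta(1+\delta)}{1-2\delta},\qquad \theta=\max\{1-4\delta,0\}.
\]
We need only two facts about the size of $y$:
\begin{align}
\rho&\le 1+1/\delta &&\text{if }\delta>0,\label{R}\\
\inf_t\,\bigl(\kappa\rho-\rho^2-\theta/\ts\bigr)&>0 &&\text{if }\delta<1/2.\label{box}
\end{align}
They follow from a single step of Wright's classical estimate \cite{wright}.

Let $M=\sup x$ and $-L=\inf x$. To estimate either one, we may assume that it is
attained at $t=0$, by passing to a limit of translates. Then
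$y(-\tau)=-\delta y(0)$, and $y>-1$ gives \eqref{R}. For $1/4\le\delta<1/2$ we
have $\theta=0$ and $\rho\le5<\kappa$, so \eqref{box} holds too.

Now let $\delta\in[\delta_0,\delta_1]\subset[0,1/4]$. Put $\lambda=1+\delta_1$
and take $\bar\tau\ge\ts(\delta_1)$. If $x(0)=M>0$, then $x$ has a last zero $t_0$
in $[-\tau,0)$. After $t_0$ we have $\dot x\le-y_-$ up to time $0$. Before $t_0$,
the bound $\dot x\le\lambda$ gives $x(t_0-s)\ge-\lambda s$. Hence
\begin{equation}\label{M}
M\le\int_0^{\bar\tau}(1-e^{-\lambda s})\,ds
=\bar\tau-\frac{1-e^{-\lambda\bar\tau}}\lambda .
\end{equation}
Let $\bar M$ be an upper bound for the right-hand side, and let $U=e^{\bar M}-1$.
Then $\dot x\ge-\lambda U$, and the same argument at a negative minimum gives
\begin{equation}\label{L}
L\le\int_0^{\bar\tau}\bigl(e^{\min\{\bar M,\,\lambda Us\}}-1\bigr)\,ds
=\bar\tau U-\frac{\bar M+\bar M/U-1}\lambda .
\end{equation}
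In the following table, $\bar L$ is an upper bound for \eqref{L}, and
$\rho_0\le e^{-\bar L}$.
\[
\begin{array}{c|cccc|cc}
[\delta_0,\delta_1]&\bar\tau&\bar M&\bar L&\rho_0&
\rho_0(\kappa(\delta_0)-\rho_0)&(1-4\delta_0)/\ts(\delta_0)\\ \hline
{[0,\,0.06]}   &1.634&0.858&1.76&0.172 &>0.658&<0.637\\
{[0.06,\,0.11]}&1.692&0.929&2.11&0.121 &>0.486&<0.466\\
{[0.11,\,0.15]}&1.742&0.990&2.45&0.086 &>0.363&<0.332\\
{[0.15,\,0.20]}&1.809&1.071&2.95&0.0523&>0.232&<0.230\\
{[0.20,\,0.25]}&1.884&1.160&3.58&0.027 &>0.128&<0.111
\end{array}
\]
In each row $\rho_0\le\rho\le3.2$. Since $\kappa$ increases and $\theta/\ts$
decreases with $\delta$, the concave function of $\rho$ in \eqref{box} is
positive at $\rho_0$. It is also positive at $3.2$, because $\kappa\ge4$. This
proves \eqref{box}.

\subsection*{Signals and their inner products}

Write $[F]=\int_{-T}^TF(t)\,dt$ and $\varepsilon_T=\sup_{|t|\ge T/2}|y(t)|$. The
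symbols $\simeq$ and $\lesssim$ denote equality and inequality up to an
\emph{additive} error $O(\varepsilon_T)$ as $T\to\infty$. If $F$ is a polynomial
without constant term in finitely many translates of $y$, then
$[F_\pm]\simeq[F]$ and $[\dot F]\simeq0$.

We use the signals
\[
X=\dot x=-\delta y-y_-,\qquad Z=\delta y+y_+,\qquad m=y+y_+,
\]
\[
e=Z-X,\qquad p=\rho e,\qquad q=yX=\dot y-X,\qquad w=Z-\dot y=e-q,\qquad v=w-q_+,
\]
and the quantities
\[
S=[y^2],\qquad D=-[yX^2],\qquad Q=[q^2],\qquad W=[\rho e^2].
\]
The plan is to bound $D$ from above by comparing angles, and then to compute it
in a way that is incompatible with those bounds.

Since $\dot y=\rho X$, we have $[f(y)X]\simeq0$ and $[f(y)\dot y]\simeq0$ for every
polynomial $f$. We use this freely, after substituting $y_-=-\delta y-X$. The case
$f(y)=y$ is the passivity relation, and it gives
\begin{equation}\label{pass}
[yy_\pm]\simeq-\delta S,\qquad [X^2]\simeq[Z^2]\simeq\omega^2S .
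\end{equation}
Moreover $[\dot yy_+]\simeq-[y\dot y_+]\simeq-[y_-\dot y]$, so that
\begin{equation}\label{der}
[\dot yZ]\simeq[\dot yy_+]\simeq[\rho X^2]\simeq\omega^2S-D,\qquad
[\dot y^2]\simeq\omega^2S-2D+Q .
\end{equation}
In particular $[w^2]\simeq Q$. As $w-v=q_+$, this means that
\begin{equation}\label{I1}
[v^2]\simeq2[vw].
\end{equation}

Next, $v=(1-\delta)(y_+-y)-\dot m$. By \eqref{pass} and \eqref{der},
\[
[m^2]\simeq2(1-\delta)S,\qquad [(y_+-y)^2]\simeq2(1+\delta)S,\qquad
[(y_+-y)\dot m]\simeq2(\omega^2S-D).
\]
Expanding $v^2$, we get
\begin{equation}\label{mdot}
[\dot m^2]-\omega^2[m^2]\simeq[v^2]-4(1-\delta)D .
\end{equation}
Finally, $e=y_++2\delta y+y_-$, and \eqref{pass} gives
\begin{equation}\label{mm}
[m(m_++\delta m)]\simeq(1-2\delta^2)S+[y_+y_-]\simeq\tfrac12[e^2].
\end{equation}

\subsection*{The angle supplied by the delay}

Let $u\ne0$ be a $C^1$ function with compact support. Its normalized translates
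form a curve on the unit sphere of $L^2(\R)$, with constant speed
$\norm{\dot u}/\norm u$. Angle is geodesic distance on that sphere, so the angle
$\phi\in[0,\pi]$ between $u$ and $u_+$ satisfies
\begin{equation}\label{speed}
\phi\le\tau\norm{\dot u}/\norm u .
\end{equation}
This is the continuous form of the triangle inequality used in \cite{sontag}; in
quantum mechanics it is the Mandelstam--Tamm bound \cite{mt}. As $\sin\phi/\phi$
decreases on $[0,\pi]$, the function $2\cos\phi+\phi^2/\ts$ attains its minimum
over that interval at $\ps$. Together with \eqref{speed} and $\tau\le\ts$, this
yields
\begin{equation}\label{angle}
2\ip u{u_++\delta u}+\ts\bigl(\norm{\dot u}^2-\omega^2\norm u^2\bigr)\ge0 .
\end{equation}

We apply \eqref{angle} to $y$ and to $m$, each multiplied by a smooth cutoff that
equals $1$ on $[-T,T]$, vanishes outside $[-T-1,T+1]$, and is bounded in $C^1$
uniformly in $T$. The cutoff changes each term by $O(\varepsilon_T)$. By
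\eqref{pass}, \eqref{der}, \eqref{mdot} and \eqref{mm}, the results are
\begin{align}
D&\lesssim\tfrac12Q,\label{A1}\\
4(1-\delta)D&\lesssim[v^2]+[e^2]/\ts .\label{A2}
\end{align}

For $\delta\le3/4$ we sharpen \eqref{A1} in the frequency domain, as is customary
with integral quadratic constraints \cite{iqc}. Let
$g(\phi)=3\sin\phi/\phi-\cos\phi$. The function $-\phi^2g'(\phi)$ vanishes at $0$,
and its derivative $\phi(\sin\phi-\phi\cos\phi)$ is nonnegative on $[0,\pi]$. So
$g$ decreases on $[0,\pi]$. For $\phi\ge\pi$ we have
$g(\phi)\le\sqrt{1+9/\pi^2}<1.4$, whereas
\[
g_*:=g(\ps)=3/\ts+\delta\;\ge\;g(\arccos(-3/4))\;>\;1.5 .
\]
The even function $4\cos\phi+\phi\sin\phi+g_*\phi^2/2$ has derivative
$\phi\,(g_*-g(\phi))$. It therefore attains its minimum over $\R$ at $\pm\ps$.
Taking $\phi$ to be $\tau$ times the frequency, Plancherel's theorem gives
\[
4\ip u{u_++\delta u}+\tau\ip{\dot u}{u_+}-\ts\omega^2\norm u^2
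+\frac{g_*}2\bigl(\tau^2\norm{\dot u}^2-\ts^2\omega^2\norm u^2\bigr)\ge0 .
\]
We apply this to the cutoff of $y$. Since $[\dot yy_+]\simeq[\rho X^2]\ge0$, the
coefficients $\tau$ and $\tau^2$ may be increased to $\ts$ and $\ts^2$. We obtain
$2D\lesssim(3+\delta\ts)(Q-2D)$, that is,
$D\lesssim\frac{3+\delta\ts}{2(4+\delta\ts)}Q$. Now $\delta\ts<1$ at $\delta=1/3$,
and $\delta\ts<3$ at $\delta=3/4$. Therefore
\begin{equation}\label{A3}
D\lesssim\tfrac25Q\quad\text{if }\delta\le\tfrac13,\qquad\qquad
D\lesssim\tfrac37Q\quad\text{if }\delta\le\tfrac34 .
\end{equation}

\subsection*{Three identities}

Let $B=[y^3]$ and $C=\delta(1+\delta)B-D$. We claim that
\begin{align}
(1+\delta)D&\simeq W-[pw]+\tfrac12[v^2]+2\delta Q,\label{I2}\\
W&\simeq(2\delta-1)C,\label{I3}\\
3\delta(1-\delta)C&\simeq2(1-\delta)[pw]-[pv].\label{I4}
\end{align}
These hold for any delay. To prove them, put $K=[\dot yX^2]=[X^3]+[yX^3]$, and
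observe that
\[
[\rho X\dot X]\simeq[yX\dot X]\simeq-K/2,\qquad [y\dot yX]=Q-D,\qquad
\dot y_-=-\delta\dot y-\dot X .
\]
It follows that $[\dot y\dot y_-]\simeq-\delta[\dot y^2]+K/2$, and so
$[\dot m^2]\simeq2(1-\delta)[\dot y^2]+K$. With \eqref{der} and \eqref{mdot}, this
gives
\begin{equation}\label{vK}
[v^2]\simeq2(1-\delta)Q+K .
\end{equation}
Also,
$[y\dot yZ]\simeq[y\dot yy_+]\simeq-\frac12[y_-^2\dot y]\simeq-K/2-\delta(Q-D)$.
Since $pq=y\dot y(Z-X)$, we get
\begin{equation}\label{pq}
W-[pw]=[pq]\simeq-K/2-(1+\delta)(Q-D).
\end{equation}
Eliminating $K$ between \eqref{vK} and \eqref{pq} proves \eqref{I2}.

By \eqref{pass} and \eqref{der},
\[
W=[\rho Z^2]-2[\dot yZ]+[\rho X^2]\simeq[yZ^2]+D .
\]
Here $[yy_+^2]\simeq[y_-y^2]\simeq-\delta B$ and
$[y^2y_+]\simeq[y_-^2y]\simeq\delta^2B-D$. Hence
$W\simeq(2\delta^3+\delta^2-\delta)B+(1-2\delta)D$, which is \eqref{I3}.

For the last identity, $B\simeq[y_-^3]\simeq-\delta^3B+3\delta D-[X^3]$ shows that
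\begin{equation}\label{X3}
\delta[X^3]\simeq(2\delta-1)(1+\delta)D-(1-\delta+\delta^2)C .
\end{equation}
Since $p=\rho Z-\dot y$, we have $[pq_+]\simeq[\rho_-Z_-q]-[\dot y_-q]$, where
\begin{align*}
[\rho_-Z_-q]&=[(1-\delta y-X)(\omega^2y-\delta X)\,yX]
\simeq\delta D+(2\delta^2-1)Q+\delta\bigl(K-[X^3]\bigr),\\
[\dot y_-q]&\simeq-\delta(Q-D)+K/2 .
\end{align*}
Subtracting, and then using \eqref{pq} and \eqref{X3}, we find
\[
[pq_+]\simeq(2\delta-1)\bigl((1+\delta)Q+K/2\bigr)-\delta[X^3]
\simeq(1-\delta+\delta^2)C-(2\delta-1)[pq].
\]
Substituting $[pq_+]=[pw]-[pv]$ and $[pq]\simeq(2\delta-1)C-[pw]$ gives \eqref{I4}.

\subsection*{Combining the estimates}

We now show that
\begin{equation}\label{goal}
[e^2]\lesssim0\quad\text{if }\delta<\tfrac12,\qquad\qquad
[q^2]\lesssim0\quad\text{if }\delta\ge\tfrac12 .
\end{equation}

\emph{The case $0\le\delta<1/2$.} Eliminating $[pw]$ and $C$ from
\eqref{I2}--\eqref{I4} leaves
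\[
4\omega^2D\simeq\kappa W-2[pv]+2(1-\delta)[v^2]+8\delta(1-\delta)Q .
\]
On the other hand, $(1+\delta-\theta)D\lesssim2\delta Q$. For $\delta\le1/3$ this
follows from \eqref{A3}, because $0\le1+\delta-\theta\le5\delta$. For
$\delta\ge1/3$ it follows from \eqref{A1}. Multiplying it by $4(1-\delta)$ and
adding $\theta$ times \eqref{A2}, we get
\[
4\omega^2D\lesssim\theta[v^2]+\theta[e^2]/\ts+8\delta(1-\delta)Q .
\]
We compare the last two displays, using $2(1-\delta)-\theta\ge1$ and
$v^2-2pv\ge-p^2$. The result is
\[
\bigl[(\kappa\rho-\rho^2-\theta/\ts)\,e^2\bigr]\lesssim0,
\]
and \eqref{goal} follows from \eqref{box}.

\emph{The case $3/4\le\delta<1$.} By \eqref{R}, $\rho\le7/3$, so
$\rho e^2-pw\ge-\frac7{12}w^2$. Recall that $[w^2]\simeq Q$. Then \eqref{I2} and
\eqref{A1} give $\bigl(\frac{3\delta-1}2-\frac7{12}\bigr)Q\lesssim0$, and the
coefficient is positive.

\emph{The case $1/2\le\delta<3/4$.} With $\ell=(11\delta-3)/7$, \eqref{I2} and
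\eqref{A3} give
\begin{equation}\label{mid}
W-[pw]+\tfrac12[v^2]+\ell[w^2]\lesssim0 .
\end{equation}
By \eqref{R}, $W\ge\frac\delta{1+\delta}[p^2]$. If $\delta=1/2$, then \eqref{I3}
forces $[p^2]\simeq0$. Since $pw\le p^2+w^2/4$ and $\ell>1/4$, we conclude that
$Q\lesssim0$.

If $\delta>1/2$, we add to \eqref{mid} the two relations
\[
\frac{3\delta(1-\delta)}{2(2\delta-1)}W-(1-\delta)[pw]+\tfrac12[pv]\simeq0,\qquad
\tfrac18[v^2]-\tfrac14[vw]\simeq0,
\]
which come from \eqref{I3}, \eqref{I4} and \eqref{I1}. The terms containing $v$
are then $\frac58v^2+\frac12v(p-w/2)\ge-\frac1{10}(p-w/2)^2$. Therefore
\begin{equation}\label{form}
\bigl[(A-0.1)p^2-(1.9-\delta)pw+(\ell-0.025)w^2\bigr]\lesssim0,
\end{equation}
where
\[
A=\frac{\delta(2-\delta)}{1+\delta}\cdot\frac{3\delta-1}{2(2\delta-1)} .
\]
It remains to check that this quadratic form is positive definite. Put
$s=2\delta-1\in(0,1/2)$. The first factor of $A$ equals
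$\frac12+\frac{s(1-\delta)}{2(1+\delta)}\ge\frac12+\frac s{14}$, and the second
equals $\frac{1+3s}{4s}$. So
\[
A-0.1\ge\frac{1+2.3s}{8s},\qquad \ell-0.025\ge0.33+0.78s,\qquad
1.9-\delta=1.4-0.5s .
\]
Definiteness now follows from
\[
(1+2.3s)(0.33+0.78s)-2s(1.4-0.5s)^2\;\ge\;0.33-2.381s+4.344s^2\;>\;0,
\]
where we used $s^3\le s^2/2$, and the last polynomial has negative discriminant.
Thus \eqref{form} gives $Q\lesssim0$, and \eqref{goal} is proved.

\subsection*{Conclusion}

Let $F=e$ if $\delta<1/2$, and $F=q$ otherwise. We first check that a bounded
entire solution with $F\equiv0$ must vanish. If $q\equiv0$, then
$y\dot y=\rho q\equiv0$. So $y$ is constant, and hence zero. If $e\equiv0$, then
$y_++y_-=-2\delta y$, and consequently
\[
X_++2\delta X+X_-=0,\qquad 2X=y_+-y_-,\qquad X_-=y+\delta y_- .
\]
These give $q_++q_-=(y_--y_+)(1-2\delta^2)y=-2(1-2\delta^2)q$, and so
\[
0=\dot e=q_++2\delta q+q_-=-2(1-2\delta)(1+\delta)\,q .
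\]
For $\delta<1/2$ we are back to the case $q\equiv0$.

Since $\varepsilon_T$ is bounded, \eqref{goal} shows that $F\in L^2(\R)$. Every
locally uniform limit of translates $y(\cdot+t_i)$ with $|t_i|\to\infty$ is thus a
bounded entire solution with $F\equiv0$, and is zero. By the Arzel\`a--Ascoli
theorem, it follows that $\varepsilon_T\to0$. Using \eqref{goal} once more, we get
$F\equiv0$, and so $y\equiv0$. This proves the Theorem when \eqref{cond} holds.
The Corollary is the case $\delta=0$, $\tau=\alpha$.

\section{Linear Systems}\label{lin}

The linearization of \eqref{y} is $\dot y=-\delta y-y_-$, with characteristic
equation
\[
\mu+\delta+e^{-\mu\tau}=0 .
\]
Its analysis is classical \cite{hale}. For small $\tau$, all roots have negative
real part. The only possible roots on the imaginary axis are $\pm i\omega$, and
they occur exactly when $\omega\tau\equiv\ps$ modulo $2\pi$. At such a root,
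\[
\operatorname{Re}\Bigl(\frac{d\mu}{d\tau}\Bigr)^{-1}
=\operatorname{Re}\Bigl(-\frac1{\mu(\mu+\delta)}-\frac\tau\mu\Bigr)=1,
\]
so every crossing is from left to right. For $\tau>\ts$ there is therefore a root
with positive real part, and $N^*$ is unstable. This is the remaining assertion
of the Theorem.

In the linear case the angle argument takes only a few lines, and it shows why the
constant comes out exactly. Take a nonzero periodic solution of the linearized
equation, with norms computed over one period. Multiplying the equation by $y$
gives $\ip y{y_-}=-\delta\norm y^2$, so the angle between $y$ and $y_-$ is $\ps$.
Squaring the equation then gives $\norm{\dot y}=\omega\norm y$. By \eqref{speed},
$\ps\le\tau\omega$, with equality only if the translates of $y$ move along a great
circle, that is, only if $y$ is a sinusoid. For the nonlinear equation the angle is
still $\ps$, by \eqref{pass}, and only the speed changes. The identities
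\eqref{I2}--\eqref{I4} show that this change can never close the loop at a shorter
delay.

\begin{thebibliography}{99}

\bibitem{ar} M. Anikushin and A. Romanov, Frequency conditions for the global
stability of nonlinear delay equations with several equilibria, arXiv:2306.04716.

\bibitem{bckn} B. B\'anhelyi, T. Csendes, T. Krisztin and A. Neumaier, Global
attractivity of the zero solution for Wright's equation, \emph{SIAM J. Appl. Dyn.
Syst.} 13 (2014), 537--563.

\bibitem{vdbj} J. B. van den Berg and J. Jaquette, A proof of Wright's conjecture,
\emph{J. Differential Equations} 264 (2018), 7412--7462.

\bibitem{diaz} M. D\'iaz, K. Has\'ik, J. Kopfov\'a and S. Trofimchuk, Global
stability of Wright-type equations with negative Schwarzian, arXiv:2502.15965.

\bibitem{flot} T. Faria, E. Liz, J. J. Oliveira and S. Trofimchuk, On a generalized
Yorke condition for scalar delayed population models, \emph{Discrete Contin. Dyn.
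Syst.} 12 (2005), 481--500.

\bibitem{gnr} I. Gy\H{o}ri, Y. Nakata and G. R\"ost, Unbounded and blow-up solutions
for a delay logistic equation with positive feedback, \emph{Commun. Pure Appl.
Anal.} 17 (2018), 2845--2854.

\bibitem{hale} J. K. Hale and S. M. Verduyn Lunel, \emph{Introduction to Functional
Differential Equations}, Springer, 1993.

\bibitem{kuang} Y. Kuang, \emph{Delay Differential Equations with Applications in
Population Dynamics}, Academic Press, 1993.

\bibitem{lenhart} S. M. Lenhart and C. C. Travis, Global stability of a biological
model with time delay, \emph{Proc. Amer. Math. Soc.} 96 (1986), 75--78.

\bibitem{ltt} E. Liz, V. Tkachenko and S. Trofimchuk, A global stability criterion
for scalar functional differential equations, \emph{SIAM J. Math. Anal.} 35 (2003),
596--622.

\bibitem{ltt2} E. Liz, E. Trofimchuk and S. Trofimchuk, Mackey--Glass type delay
differential equations near the boundary of absolute stability,
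arXiv:math/0111318.

\bibitem{mt} L. Mandelstam and I. Tamm, The uncertainty relation between energy and
time in non-relativistic quantum mechanics, \emph{J. Phys. (USSR)} 9 (1945),
249--254.

\bibitem{iqc} A. Megretski and A. Rantzer, System analysis via integral quadratic
constraints, \emph{IEEE Trans. Automat. Control} 42 (1997), 819--830.

\bibitem{seifert} G. Seifert, On a delay-differential equation for single specie
population variations, \emph{Nonlinear Anal.} 11 (1987), 1051--1059.

\bibitem{sontag} E. D. Sontag, A notion of passivity gain and a generalization of
the ``secant condition'' for stability, arXiv preprint, March 2005; published as
Passivity gains and the ``secant condition'' for stability, \emph{Systems Control
Lett.} 55 (2006), 177--183.

\bibitem{wright} E. M. Wright, A non-linear difference-differential equation,
\emph{J. Reine Angew. Math.} 194 (1955), 66--87.

\end{thebibliography}

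\end{document}
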